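\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[inner=3cm,outer=3cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\title[Local gradient bounds for anisotropic flows]{Local gradient bounds for anisotropic mean curvature flow with a general area integrand}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the gradient of a graph moving by anisotropic mean curvature flow in terms of its height, locally in both space and time. The area integrand need only be uniformly elliptic. The bound has the optimal order when the integrand is a norm, and in general its exponent is optimal up to a logarithmic factor.
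\end{abstract}

\maketitle

\section{Introduction}

The graph of a function $u(x,t)$, $x\in\R^n$, moves by mean curvature when
\[
u_t=\Big(\delta_{ij}-\frac{u_iu_j}{1+|Du|^2}\Big)u_{ij}.
\]
This equation degenerates as $|Du|\to\infty$, so its regularity theory begins with a gradient bound. Ecker and Huisken \cite{EH} found a bound that is local in space and depends on the initial gradient. Evans and Spruck \cite{ES} removed that dependence. Colding and Minicozzi \cite{CM} proved the explicit estimate
\begin{equation}\label{CM}
|Du(0,t)|\le\exp\Big\{C\Big(1+t^{-1}\sup_{B_R}|u(\cdot,0)|^2\Big)\Big\},\qquad R\ge C\sqrt t,
\end{equation}
and showed that the quadratic exponent is sharp.

Clutterbuck \cite{Cl} extended estimates of this type to anisotropic mean curvature flow, for short times and under two hypotheses on the area integrand. Its third derivatives must be small compared with its second derivatives, and it must be invariant under reflection in the horizontal hyperplane. Andrews and Clutterbuck \cite{AC} treated arbitrary integrands for periodic solutions and for boundary value problems, by a method that is not local in space. They note that without the hypotheses of \cite{Cl}, fully interior estimates were known only for $n=1$ (see \cite[Theorem 11.18]{Li} and \cite{NT,AC1}). Later work treats entire Lipschitz graphs \cite{CKN} and further boundary conditions \cite{CY}, but we know of no local estimate for general integrands when $n\ge2$.

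Here we remove both hypotheses, and the restriction to short times, in every dimension.

The area integrand is a function $F:\R^{n+1}\to[0,\infty)$, positively homogeneous of degree one and $C^3$ away from the origin. We assume that for some $\Lambda\ge1$,
\begin{equation}\label{ell}
\Lambda^{-1}\le F(\nu)\le\Lambda,\qquad
\Lambda^{-1}|\tau|^2\le D^2F|_\nu(\tau,\tau)\le\Lambda|\tau|^2
\qquad(|\nu|=1,\ \tau\perp\nu).
\end{equation}
This is the standing assumption of uniform convexity in \cite{Cl}. As in \cite{An,Cl}, the flow of a graph is
\begin{equation}\label{flow}
u_t=a^{ij}(Du)u_{ij},\qquad a^{ij}(p)=F(p,-1)F_{ij}(p,-1),
\end{equation}
where repeated indices are summed from $1$ to $n$. Solutions are of class $C^3$. We call $F$ \emph{even} if $F(-b)=F(b)$ for all $b$, that is, if $F$ is a norm.

\begin{example}
Every $C^3$ norm whose unit sphere has positive curvature satisfies \eqref{ell}, however close it is to a crystalline norm. The integrand $|b|+b_0\cdot b$, with $0<|b_0|<1$, satisfies \eqref{ell} and is not even.
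\end{example}

\begin{theorem}[Interior estimate]\label{general}
Let $u\ge0$ solve \eqref{flow} on $B_R(0)\times(0,T]$, and put $M=u(0,T)$. Then
\[
|Du(0,T)|\le\exp\Big\{C\Big(1+\frac{M^2}{T}+\frac{M^2}{R^2}\log\Big(e+\frac MR\Big)\Big)\Big\},
\]
where $C$ depends only on $n$ and $\Lambda$.
\end{theorem}

\begin{theorem}[Interior estimate for norms]\label{even}
If in addition $F$ is even, then
\[
|Du(0,T)|\le\exp\Big\{C\Big(1+\frac{M^2}{T}+\frac{M^2}{R^2}\Big)\Big\},
\]
where $C$ depends only on $n$ and $\Lambda$.
\end{theorem}

Only a one-sided bound on the height is needed, and the constants do not involve $D^3F$. Theorem \ref{even} implies \eqref{CM} for every even $F$ (see the remark in Section \ref{sec:main}). Its exponent cannot be improved for any integrand.

\begin{theorem}\label{sharp}
Let $F$ be smooth away from the origin. There are $c,M_0>0$, depending on $n$ and $F$, with the following property. Let $R,T>0$, with $T\le R^2$ if $n=1$. Put $\rho=\min\{R,\sqrt T\}$ and let $M\ge M_0\rho$. Then \eqref{flow} has a solution on $B_R(0)\times(0,T]$ with
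\[
0\le u\le M,\qquad |Du(0,T)|\ge\exp(cM^2/\rho^2).
\]
\end{theorem}

In particular, for $n\ge2$ the bound $\exp C(1+M/R)$ for minimal graphs \cite{BDM} is not recovered as $T\to\infty$.

The flow in \cite{An} also allows a mobility $m$, a positive function on $\R^{n+1}\setminus\{0\}$ that is homogeneous of degree zero:
\begin{equation}\label{mflow}
u_t=m(Du,-1)\,a^{ij}(Du)u_{ij}.
\end{equation}
In \cite{Cl} it is taken to be $1$. We can treat all mobilities for curves and surfaces, and a class of them in higher dimensions.

\begin{theorem}\label{mobility}
Let $m$ be of class $C^2$. Suppose that $n\le2$, or that $F\sqrt m$ is convex. Then Theorem \ref{general} holds for \eqref{mflow}, with $C$ depending on $n$, $F$ and $m$.
\end{theorem}

Part (i) of the next result extends the existence theorem of \cite{CKN} for \eqref{flow} from Lipschitz to continuous data of arbitrary growth.

\begin{corollary}\label{cor}
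Let $F$ be smooth away from the origin.
\begin{enumerate}
\item[(i)] For every continuous $u_0:\R^n\to\R$ there is a smooth solution of \eqref{flow} on $\R^n\times(0,\infty)$ that converges locally uniformly to $u_0$ as $t\to0$.
\item[(ii)] A solution on $\R^n\times(-\infty,0]$ with $u\ge-K(1+|x|+|t|^{1/2})$ for some $K\ge0$ is an affine function of $x$ alone.
\end{enumerate}
\end{corollary}

Two questions are left open. We do not know whether the logarithm in Theorem \ref{general} is needed when $F$ is not even; it matters only if $M>R$ and $T>R^2/\log(e+M/R)$. Nor do we know whether Theorem \ref{mobility} holds for all mobilities when $n\ge3$.

The proofs in \cite{EH,ES,CM,Cl} use the maximum principle, in the manner of Korevaar \cite{Ko}, and in the anisotropic case this produces terms in $D^3F$. We use integral estimates, where these terms stay inside a divergence. For stationary graphs that approach goes back to \cite{BDM,Tr}, and in the anisotropic case to \cite{LU,Si}. The flow adds a difficulty: a cut-off function is transported at a speed proportional to the curvature. We control this term with the first variation formula, as Brakke \cite{Br} did for spherical barriers, and apply it to a small power of the gradient function. For Theorem \ref{general} the test field is vertical, which is related to the use of the height as a test function in \cite{Tr}. For Theorem \ref{even} it is of the kind used by Solomon and White \cite{SW} for stationary varifolds.

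Section \ref{sec:F} contains two inequalities for $F$, and Section \ref{sec:int} the integral formulae. Theorems \ref{general} and \ref{even} and Corollary \ref{cor} are proved in Section \ref{sec:main}, Theorem \ref{sharp} in Section \ref{sec:sharp}, and Theorem \ref{mobility} in Section \ref{sec:mob}. Unless we say otherwise, $c$ and $C$ are positive constants depending only on $n$ and $\Lambda$.

\section{Two inequalities for the function $F$}\label{sec:F}

By \eqref{ell}, $F$ is convex. Together with homogeneity this gives, for $\omega\ne0$ and all $b$,
\begin{equation}\label{euler}
DF(\omega)\cdot\omega=F(\omega),\qquad D^2F|_\omega(\omega,\cdot)=0,\qquad DF(\omega)\cdot b\le F(b).
\end{equation}
In particular $|DF|\le\Lambda$.

\begin{lemma}\label{gap}
For unit vectors $e$ and $\nu$,
\[
F(e)-DF(\nu)\cdot e\ge\frac{|e-\nu|^2}{2\Lambda},\qquad |DF(e)-DF(\nu)|\le2\Lambda|e-\nu|.
\]
\end{lemma}

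\begin{proof}
Let $e(\theta)$, $0\le\theta\le\theta_0\le\pi$, be a unit-speed arc of a great circle from $\nu$ to $e$. The function $g(\theta)=F(e(\theta))-DF(\nu)\cdot e(\theta)$ satisfies $g(0)=g'(0)=0$ and $g''+g=D^2F|_{e(\theta)}(e',e')\ge\Lambda^{-1}$. Hence
\[
g(\theta_0)=\int_0^{\theta_0}\sin(\theta_0-\theta)(g''+g)\,d\theta\ge\frac{1-\cos\theta_0}{\Lambda}=\frac{|e-\nu|^2}{2\Lambda}.
\]
For the second inequality, $|\frac{d}{d\theta}DF(e(\theta))|\le\Lambda$ and $\theta_0\le2|e-\nu|$.
\end{proof}

Given $\omega$ with $F(\omega)=1$, put $\xi=DF(\omega)$. For $b,Y\in\R^{n+1}$ define
\begin{equation}\label{syE}
s=b\cdot\xi,\qquad y=Y\cdot\omega,\qquad E=Y\cdot b-sy,
\end{equation}
and let $b^\top$ be the component of $b$ orthogonal to $\omega$. The next lemma is the only place where evenness is used. The quantity $E$ in it is the one appearing in the scalar atomic condition of De Rosa and Tione \cite{DT}.

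\begin{lemma}\label{algebra}
If $F$ is even, $b\ne0$ and $Y=F(b)DF(b)$, then
\[
(s-y)^2\le2E,\qquad |b^\top|^2+|Y-y\xi|^2\le CE.
\]
\end{lemma}

\begin{proof}
Every term is homogeneous of degree two in $b$ and is unchanged by $b\mapsto-b$. So we may assume that $F(b)=1$ and $s\ge0$. Then $E=1-sy$, and \eqref{euler} and evenness give $s\le1$ and $|y|\le1$. Thus $2E-(s-y)^2=2-s^2-y^2\ge0$.

Let $e=b/|b|$ and $\nu=\omega/|\omega|$. By Lemma \ref{gap},
\[
E\ge1-s=|b|\big(F(e)-DF(\nu)\cdot e\big)\ge c|e-\nu|^2.
\]
On the other hand $|b^\top|\le C|e-\nu|$ and $|Y-\xi|\le C|e-\nu|$. Since $\xi\cdot\omega=1$, we have $Y-y\xi=(Y-\xi)-((Y-\xi)\cdot\omega)\xi$, and the second inequality follows.
\end{proof}

\section{Integral formulae and a mean value inequality}\label{sec:int}

In this section $u$ is a solution on the closed cylinder $\overline B_R\times[0,T]$. Points of $\R^{n+1}$ are written $X=(x,z)$. Put
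\[
N=(Du,-1),\quad W=|N|,\quad v=F(N),\quad w=\log v,\quad \omega=N/v,\quad\xi=DF(N).
\]
Then $\Lambda^{-1}W\le v\le\Lambda W$, so $d\mu=v\,dx$ is comparable to the area measure of the graph. Derivatives of $F$ are evaluated at $N$, and $\partial_i$ denotes the total derivative with respect to $x_i$. With $h=\partial_i\xi_i=F_{ij}u_{ij}$, the flow is $u_t=vh$.

Let $g^{ij}=\delta_{ij}-u_iu_j/W^2$. Let $\nabla$ be the gradient on the graph and $A=D^2u/W$ its second fundamental form, with norms taken in the induced metric. By \eqref{ell} and homogeneity,
\[
\Lambda^{-1}g^{ij}\le WF_{ij}\le\Lambda g^{ij},\qquad \Lambda^{-2}g^{ij}\le a^{ij}\le\Lambda^2g^{ij}
\]
as matrices. Therefore the quantities
\[
\langle\nabla f_1,\nabla f_2\rangle_F=a^{ij}\partial_if_1\,\partial_jf_2,\qquad |A|_F^2=F_{ij}F_{kl}u_{ik}u_{jl}
\]
satisfy $\Lambda^{-1}|\nabla f|\le|\nabla f|_F\le\Lambda|\nabla f|$ and $|A|_F\ge\Lambda^{-1}|A|$.

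A function $\phi(X,t)$ is always evaluated at $X=(x,u(x,t))$, and $D\phi$, $\phi_z$, $\phi_t$ are its derivatives as a function on $\R^{n+1}\times\R$. Since $\xi_iu_i=v+\xi_{n+1}$ by \eqref{euler},
\begin{equation}\label{chain}
\xi_i\partial_i\phi=\xi\cdot D\phi+v\phi_z.
\end{equation}

\begin{lemma}\label{identities}
Let $\Psi=\Psi(w)$ be of class $C^2$. Let $\phi(X,t)$ be a $C^1$ function and $\Phi(X,t)$ a $C^1$ vector field, both vanishing on the part of the graph over $\partial B_R$. Then
\begin{equation}\label{evol}
\begin{split}
\frac d{dt}\int\Psi\phi\,d\mu=\int\Big\{&\Psi\big(\phi_t-h\,\xi\cdot D\phi-h^2\phi\big)-\Psi'\langle\nabla w,\nabla\phi\rangle_F\\
&-(\Psi'+\Psi'')\phi|\nabla w|_F^2-\Psi'\phi|A|_F^2\Big\}\,d\mu
\end{split}
\end{equation}
and
\begin{equation}\label{var}
\int\Psi h\,\omega\cdot\Phi\,d\mu=\int\Big\{\Psi\big(\Div\Phi-\omega\cdot D_\xi\Phi\big)+\nabla\Psi\cdot\big(\Phi-(\omega\cdot\Phi)\xi\big)\Big\}\,d\mu.
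\end{equation}
Here $\Div$ is the divergence in $\R^{n+1}$ and $D_\xi$ the derivative in the direction $\xi$. Formula \eqref{var} holds for any graph and any $C^1$ function $\Psi$ on it.
\end{lemma}

\begin{proof}
We have $v_t=\xi_k\partial_k(vh)$ and
\[
\xi_k\partial_kh=\xi_k\partial_i(F_{ij}u_{jk})=\partial_i(a^{ij}\partial_jw)-|A|_F^2.
\]
Hence
\begin{equation}\label{wt}
w_t=\partial_i(a^{ij}\partial_jw)-|A|_F^2+h\,\xi_k\partial_kw.
\end{equation}
Now
\[
\frac d{dt}\int\Psi\phi\,d\mu=\int\big\{\Psi'\phi\,w_t+\Psi(\phi_t+vh\phi_z)\big\}\,d\mu+\int\Psi\phi\,\xi_k\partial_k(vh)\,dx.
\]
After an integration by parts, the last integral is
\[
-\int h\big\{\Psi'\phi\,\xi_k\partial_kw+\Psi\,\xi_k\partial_k\phi+\Psi\phi h\big\}\,d\mu.
\]
Its first term cancels the contribution of the last term of \eqref{wt}. By \eqref{chain}, its second term combines with $\Psi vh\phi_z$ to give $-\Psi h\,\xi\cdot D\phi$. Finally, since $\partial_iv=v\,\partial_iw$,
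\[
\int\Psi'\phi\,v\,\partial_i(a^{ij}\partial_jw)\,dx=-\int\big\{(\Psi'+\Psi'')\phi|\nabla w|_F^2+\Psi'\langle\nabla w,\nabla\phi\rangle_F\big\}\,d\mu.
\]
This proves \eqref{evol}.

For \eqref{var}, note that $hN=\partial_i(\xi_iN)-(\partial_1v,\dots,\partial_nv,0)$. So
\[
\int\Psi h\,N\cdot\Phi\,dx=\int\big\{v\,\partial_k(\Psi\Phi^k)-\xi_i\,N\cdot\partial_i(\Psi\Phi)\big\}\,dx.
\]
Here $\partial_k\Phi^k=\Div\Phi+N\cdot\Phi_z$, and $\xi_i\partial_i\Phi=D_\xi\Phi+v\Phi_z$ by \eqref{chain}, so the terms in $\Phi_z$ cancel. The terms in which $\Psi$ is differentiated add up to $v\,\tau^k\partial_k\Psi$, where $\tau=\Phi-(\omega\cdot\Phi)\xi$. As $\tau\cdot\omega=0$, the vector $\tau$ is tangent to the graph, and $\tau^k\partial_k\Psi=\tau\cdot\nabla\Psi$.
\end{proof}

For a point $X_1$ of the graph at time $t_1$, let
\[
P_r(X_1,t_1)=\{(x,t):|(x,u(x,t))-X_1|<r,\ t_1-r^2<t\le t_1\}.
\]

\begin{lemma}\label{mvi}
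Let $T=1$, $R\ge1$ and $X_0=(0,u(0,1))$. For $0<\alpha\le1$,
\[
v(0,1)^\alpha\le C\alpha^{-n-2}\iint_{P_{1/2}(X_0,1)}v^\alpha\,d\mu\,dt.
\]
\end{lemma}

\begin{proof}
We use Moser's iteration \cite{Mo}. Let $p\ge p_0:=2$, let $\eta(X,t)$ be a cut-off function, and put $f=v^{p/2}\eta$. Take $\Psi=e^{pw}$ and $\phi=\eta^2$ in \eqref{evol}. The term $2h\eta\,\xi\cdot D\eta$ is absorbed using $h^2\eta^2$, and the term $2p\eta\langle\nabla w,\nabla\eta\rangle_F$ using half of $p^2\eta^2|\nabla w|_F^2$. This gives
\begin{equation}\label{cacc}
\frac d{dt}\int f^2\,d\mu+c\int\big(|\nabla f|^2+|A|^2f^2\big)\,d\mu\le C\int v^p\big(|\eta\eta_t|+|D\eta|^2\big)\,d\mu,
\end{equation}
with constants independent of $p$. The rest of the proof uses the equation only through \eqref{cacc}.

For $n\ge2$, the Michael--Simon inequality \cite{MS} states that a compactly supported $C^1$ function on a $C^2$ hypersurface with mean curvature vector $\mathbf H$ satisfies
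\[
\|f\|_{L^{n/(n-1)}}\le C(n)\int\big(|\nabla f|+|\mathbf H||f|\big).
\]
Apply it to $|f|^{2(n-1)/(n-2)}$ if $n\ge3$, and to $f^2$ if $n=2$. If $n=1$, use $\sup f^2\le2\int|f||\nabla f|$ instead. Since $|\mathbf H|\le\sqrt n|A|$, H\"older's inequality gives in each case
\[
\int|f|^{2\chi}\,d\mu\le C\Big(\int f^2\,d\mu\Big)^{2/n}\int\big(|\nabla f|^2+|A|^2f^2\big)\,d\mu,\qquad\chi=1+\frac2n.
\]
Let $P_r=P_r(X_1,t_1)\subset P_{1/2}(X_0,1)$ and $r_k=(1+2^{-k})r/2$. The last inequality and \eqref{cacc}, with the usual cut-off functions, yield
\[
\iint_{P_{r_{k+1}}}v^{p\chi}\,d\mu\,dt\le C\Big(4^kr^{-2}\iint_{P_{r_k}}v^p\,d\mu\,dt\Big)^\chi.
\]
Taking $p=p_0\chi^k$ and using $\sum_{k\ge0}\chi^{-k}=(n+2)/2$, we obtain
\begin{equation}\label{moser}
\sup_{P_{r/2}}v^{p_0}\le Cr^{-n-2}\iint_{P_r}v^{p_0}\,d\mu\,dt.
\end{equation}

It remains to lower the exponent. Let $I$ be the integral in the statement, and put
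\[
\theta=1-\alpha/p_0,\qquad\rho_k=\tfrac12-\tfrac14\theta^k,\qquad S_k=\sup_{P_{\rho_k}(X_0,1)}v.
\]
Apply \eqref{moser} at each point of $P_{\rho_k}(X_0,1)$, with $r=\rho_{k+1}-\rho_k=\alpha\theta^k/(4p_0)$. Then $S_k^{p_0}\le Cr^{-n-2}S_{k+1}^{p_0-\alpha}I$, so
\[
\log S_k\le\theta\log S_{k+1}+\frac1{p_0}\Big(\log(C\alpha^{-n-2}I)+(n+2)k\log\frac1\theta\Big).
\]
Multiply by $\theta^k$ and sum. The $\log S_k$ are bounded, $\sum\theta^k=p_0/\alpha$, and $\sum k\theta^k\log(1/\theta)\le p_0/\alpha$. Hence $\alpha\log S_0\le\log(C\alpha^{-n-2}I)+n+2$.
\end{proof}

\section{The interior gradient estimates}\label{sec:main}

We begin with some reductions. After halving $R$ and $T$, keeping the final time fixed, we may assume that $u$ is $C^3$ on the closed cylinder. If $T>R^2$, we discard all but the last $R^2$ units of time. After a parabolic rescaling we then have
\[
T=1,\qquad R\ge1.
\]
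These changes affect only the constants in Theorems \ref{general} and \ref{even}. Put
\[
H=4M+2,\qquad\psi=t-\frac zH-\frac{|x|^2}{R^2},\qquad b=D\psi=\Big(-\frac{2x}{R^2},-\frac1H\Big).
\]
Since $u\ge0$, on the graph we have $\psi\le1$, with $\psi\le0$ when $t=0$ or $|x|=R$. On $P_{1/2}(X_0,1)$ we have $\psi\ge\frac34-\frac14-\frac14=\frac14$.

Both theorems come from the following lemma, with different choices of $Y$.

\begin{lemma}\label{key}
There is $C_0=C_0(n,\Lambda)$ for which the following holds. Let $Y(X)$ be a $C^1$ vector field, $0<\alpha\le1$ and $q\ge4$. With the notation \eqref{syE}, define on the graph
\[
Z=1+C_0|DY|+\frac q4(s-y)^2-(q-1)E+C_0\alpha q\big(|b^\top|^2+|Y-y\xi|^2\big).
\]
Suppose that for some $Z_0,V\ge1$ we have $Z\le Z_0$ everywhere, and $Z\le0$ wherever $v\ge V$. Then
\[
v(0,1)^\alpha\le C\alpha^{-n-2}\,4^qq\,Z_0V^2R^n.
\]
\end{lemma}

\begin{proof}
Take $\Psi=e^{\alpha w}$, $\phi=\psi_+^q$ and $\Phi=q\psi_+^{q-1}Y$ in Lemma \ref{identities}. Where $\psi>0$,
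\[
\Div\Phi-\omega\cdot D_\xi\Phi=q(q-1)\psi^{q-2}E+q\psi^{q-1}(\Div Y-\omega\cdot D_\xi Y),
\]
and $\nabla\psi=b^\top$. Add to \eqref{evol} the left side of \eqref{var} minus its right side. Discarding the terms in $\Psi''$ and $|A|_F^2$, we find
\begin{align*}
\frac d{dt}\int v^\alpha\phi\,d\mu\le\int_{\{\psi>0\}}v^\alpha\Big\{&q\psi^{q-1}(1+C|DY|)-q(q-1)\psi^{q-2}E\\
&-q\psi^{q-1}h(s-y)-\psi^qh^2\\
&+C\alpha q\psi^{q-1}|\nabla w|\big(|b^\top|+|Y-y\xi|\big)-c\alpha\psi^q|\nabla w|^2\Big\}\,d\mu.
\end{align*}
The second line is at most $\frac14q^2\psi^{q-2}(s-y)^2$. The third is at most $C\alpha q^2\psi^{q-2}(|b^\top|^2+|Y-y\xi|^2)$. Since $\psi\le1$, it follows that
\[
\frac d{dt}\int v^\alpha\phi\,d\mu\le q\int v^\alpha\psi_+^{q-2}Z\,d\mu\le qZ_0\int_{\{v<V\}}v^{1+\alpha}\,dx\le CqZ_0V^2R^n.
\]
Now $\phi=0$ at $t=0$, and $\phi\ge4^{-q}$ on $P_{1/2}(X_0,1)$. Integrate in time and apply Lemma \ref{mvi}.
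\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Shrinking the ball if necessary, assume that $1\le R\le H$. Then $|b|\le3/R$. For a constant $K\ge1$ to be chosen, put
\[
B=\frac{KH}R,\qquad Y=-\frac BR\,e_{n+1},\qquad\alpha=B^{-2},\qquad q=R^2+3.
\]
Then
\[
DY=0,\qquad Y\cdot b=\frac K{R^2},\qquad y=\frac B{Rv},\qquad|s|\le\frac CR,\qquad|Y-y\xi|\le\frac{CB}R.
\]
As $q-1\ge\frac34q$, there is a constant $C_1$, independent of $K$, such that
\begin{equation}\label{Zvert}
Z\le1+\frac q{R^2}\Big\{C_1\Big(1+\frac{B^2}{v^2}+\alpha B^2\Big)-\frac34K\Big\}.
\end{equation}
Fix $K\ge4C_1+2$, depending only on $n$ and $\Lambda$. Where $v\ge B$ we get $Z\le1-q/R^2\le0$. Everywhere $v\ge\Lambda^{-1}$, so $Z\le CB^2$. Lemma \ref{key} with $V=B$ now gives
\[
\log v(0,1)\le CB^2(R^2+\log B)\le C\Big(H^2+\frac{H^2}{R^2}\log\Big(e+\frac HR\Big)\Big).
\]
Recall that $H=4M+2$ and $|Du|\le\Lambda v$. If the ball was shrunk to radius $H$, the right side is at most $C(1+M^2)$. Otherwise we use $H/R\le4M/R+2$. In both cases the theorem follows.
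\end{proof}

\begin{proof}[Proof of Theorem \ref{even}]
We may take $R=1$. Choose $Y=F(b)DF(b)$. This field is $C^1$ because $b$ never vanishes, and $|DY|\le C$ because $|D^2(F^2/2)|\le C$. By Lemma \ref{algebra},
\[
Z\le C+\frac q2E-\frac{3q}4E+C\alpha qE.
\]
Fix $\alpha=\alpha(n,\Lambda)\in(0,1]$ so that the last term is at most $qE/8$. A second application of Lemma \ref{algebra} gives
\[
Z\le C_2-c_2\,q\,|b^\top|^2,
\]
where $C_2\ge1$ and $c_2>0$ depend only on $n$ and $\Lambda$.

Let $V=5\Lambda H$. Where $v\ge V$ we have $|Du|\ge4H$. Pairing $b$ with the unit tangent vector $W^{-1}(Du/|Du|,|Du|)$ shows that at such points
\[
|b^\top|\ge\frac1W\Big(\frac{|Du|}H-2\Big)\ge\frac{|Du|}{2HW}\ge\frac1{4H}.
\]
So the hypotheses of Lemma \ref{key} hold with $q=4+16C_2H^2/c_2$ and $Z_0=C_2$. We conclude that $v(0,1)^\alpha\le C4^qH^4$, and hence $\log v(0,1)\le CH^2\le C(1+M^2)$.
\end{proof}

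To pass from these theorems to estimates in terms of initial data, we need a local height bound.

\begin{lemma}\label{height}
Let $u$ solve \eqref{flow} on $B_R\times(0,T]$ and be continuous on the closure. Then
\[
|u(x,t)|\le\sup_{B_R}|u(\cdot,0)|+R\qquad\text{for }|x|\le\frac R2,\quad t\le\min\Big\{T,\frac{R^2}{8n\Lambda^2}\Big\}.
\]
\end{lemma}

\begin{proof}
Let $d=R^2-|x|^2-2n\Lambda^2t$, and on $\{d>0\}$ let $U=R\log(R^2/d)+\Lambda^2t/R$. Then $U_{ij}=2R\delta_{ij}/d+U_iU_j/R$, so
\[
a^{ij}(\pm DU)U_{ij}<\frac{2n\Lambda^2R}d+\frac{\Lambda^2}R=U_t.
\]
Also $U\ge0$, and $U\to\infty$ as $d\to0$. By comparison, $|u|\le\sup_{B_R}|u(\cdot,0)|+U$. In the stated range $d\ge R^2/2$, so $U\le R$.
\end{proof}

\begin{remark}
Let $F$ be even and $r=\Lambda\sqrt{8nt}\le R$. Apply Lemma \ref{height} on $B_r$, and then Theorem \ref{even} to $u+\sup_{B_R}|u(\cdot,0)|+r$ on $B_{r/2}\times(0,t]$. The result is \eqref{CM}.
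\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
We use the interior H\"older estimate for the gradient \cite[Theorem 12.3]{Li}. It says that if $u$ solves \eqref{flow} on $B_r\times(-r^2,0]$ with $|Du|\le L$, then $Du$ has parabolic $C^\beta$ seminorm at most $Cr^{-\beta}$ on $B_{r/2}\times(-r^2/4,0]$. Here $C$ and $\beta>0$ depend on $n$, $F$ and $L$.

(i) Approximate $u_0$ locally uniformly by functions in $C_c^\infty(\R^n)$. The corresponding solutions $u^j$ are smooth and exist for all time \cite{CKN}. Lemma \ref{height}, with $R$ large, bounds them uniformly on compact sets. Theorem \ref{general} then bounds their gradients on compact subsets of $\{t>0\}$. By the H\"older and Schauder estimates, a subsequence converges smoothly on such sets to a solution $u$. Lemma \ref{height}, applied to $u^j-u_0(x_0)$ on small balls about $x_0$, shows that $u(x,t)\to u_0(x_0)$ as $(x,t)\to(x_0,0)$.

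(ii) Fix $(x_0,t_0)$. Apply Theorem \ref{general} to $u+K(1+|x_0|+|t_0|^{1/2}+2R)$ on $B_R(x_0)\times(t_0-R^2,t_0]$, and let $R\to\infty$. Then $M/R\to2K$, so $|Du|$ is bounded independently of $(x_0,t_0)$. The H\"older estimate with $r\to\infty$ shows that $Du$ is constant, and then $u_t=0$.
\end{proof}

\section{Solutions with large gradient}\label{sec:sharp}

The examples are steep walls that follow a shrinking Wulff cylinder. The barriers have the logarithmic profile of the grim reaper, which is used for the same purpose in \cite{CM}. In this section constants depend on $n$ and $F$.

\begin{proof}[Proof of Theorem \ref{sharp}]
By scaling, assume that $\rho=1$. Let $F_0(p)=F(p,0)$ for $p\in\R^n$, and let $Q$ be the Legendre transform of $F_0^2/2$. It is homogeneous of degree two, and smooth and positive away from the origin. If $p=DQ(x)\ne0$, then $x=F_0(p)DF_0(p)$, $F_0(p)^2=2Q(x)$, and $D^2Q(x)$ is the inverse of $D^2(F_0^2/2)(p)$. Hence
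\begin{equation}\label{wulff}
F_0(p)(F_0)_{ij}(p)\,Q_{ij}(x)=n-\frac{x_ix_jQ_{ij}(x)}{2Q(x)}=n-1.
\end{equation}
Put $d(x,t)=Q(x)-1+(n-1)(t-t_1)$, where $t_1\ge2$. If $n\ge2$, fix $t_1$ so large that $d(\cdot,0)<0$ at all points within distance $2$ of $\{Q\le1\}$. If $n=1$, take $t_1=2$.

On the shell $\{|d|\le\frac34,\ 0\le t\le t_1\}$ we have $c\le|Dd|\le C$. The matrix $FD^2F$ is homogeneous of degree zero and Lipschitz on the sphere. So by \eqref{wulff}, whenever $p$ is a non-negative multiple of $Dd$ at a point of the shell,
\begin{equation}\label{shell}
|d_t-a^{ij}(p)d_{ij}|\le\frac C{\sqrt{1+|p|^2}},\qquad a^{ij}(p)d_id_j\le\frac C{1+|p|^2}.
\end{equation}

\emph{The barriers.} Fix a smooth non-decreasing $g:(0,\infty)\to(-\infty,0]$ with $g=\log$ on $(0,\frac14]$ and $g=0$ on $[\frac12,\infty)$. For $k\ge1$, $\lambda>0$ and $0<\delta\le\frac18$, put
\begin{align*}
U^+&=\lambda t-k^{-1}g(-d)&&\text{on }\{d<0\},\\
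U^-&=M-1-\lambda t+k^{-1}g(d-2\delta)&&\text{on }\{d>2\delta\}.
\end{align*}
Each has the form $U^\pm=\pm\lambda t+\gamma(d)$, where $\gamma'\ge0$ vanishes outside the shell and $|\gamma''|\le Ck(1+\gamma'^2)$. By \eqref{shell},
\[
\big|U^\pm_t-a^{ij}(DU^\pm)U^\pm_{ij}\mp\lambda\big|=\big|\gamma'(d_t-a^{ij}d_{ij})-\gamma''a^{ij}d_id_j\big|\le C_3k.
\]
With $\lambda=(C_3+1)k$, therefore, $U^+$ is a strict supersolution and $U^-$ a strict subsolution. Choose $k$ so that $\lambda t_1=M/8$, and let $\delta=e^{-kM/8}$. If $M_0$ is large, then $k\ge1$, $\delta\le\frac18$ and $M\ge8$.

\emph{The solution.} Take a smooth $u_0$ with $0\le u_0\le M$, equal to $0$ where $d(\cdot,0)\le0$ and to $M$ where $d(\cdot,0)\ge\delta$. Let $\zeta(t)$ be smooth and non-decreasing, equal to $0$ for $t\le0$ and to $1$ for $t\ge\varepsilon$. Solve
\[
u_t=a^{ij}(Du)u_{ij}+\zeta'(t)u_0(x)\quad\text{on }\R^n\times\R,\qquad u=0\quad\text{for }t\le0.
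\]
Comparison with translates gives $|Du|\le\sup|Du_0|$, so the uniformly parabolic theory provides a smooth solution for all time. Again by comparison, $0\le u\le M$, and $u\ge\zeta u_0-Lt$ for $t\ge0$, where $L$ depends on $u_0$ but not on $\varepsilon$. Fix $\varepsilon\le1$ with $L\varepsilon\le1$ and $(n-1)\varepsilon\le\delta$.

The forcing term vanishes on $\{d<0,\ t\ge0\}$, so $u\le U^+$ there for $t\le t_1$. At time $\varepsilon$ we have $u\ge M-1\ge U^-$ on $\{d>2\delta\}$, so $u\ge U^-$ on that set for $\varepsilon\le t\le t_1$. At time $t_1$ these inequalities give
\[
u\le\tfrac14M\quad\text{on }\{Q=1-\delta\},\qquad u\ge\tfrac58M\quad\text{on }\{Q=1+3\delta\}.
\]
Along a ray from the origin, the two sets are at most $C\delta$ apart. If $M_0$ is large, there is therefore a point $x_1$ within distance $1$ of $\{Q\le1\}$ at which
\[
|Du(x_1,t_1)|\ge cM/\delta\ge\exp(cM^2).
\]

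Finally, $u$ solves \eqref{flow} on $\R^n\times[t_1-1,t_1]$, which covers the case $T=1\le R^2$. If $n\ge2$ it also solves \eqref{flow} on $B_1(x_1)\times(-\infty,t_1]$, which covers the case $R=1\le T$. Translate $(x_1,t_1)$ to $(0,T)$.
\end{proof}

\section{Flows with a mobility}\label{sec:mob}

In this section constants depend on $n$, $F$ and $m$. We keep the earlier notation, so that \eqref{mflow} reads $u_t=mvh$.

\begin{proof}[Proof of Theorem \ref{mobility}]
Let $G$ be positive and $C^2$ away from the origin, and homogeneous of degree one. Evaluate $G$ and $m$ at $N$, and put $\bar w=\log G$. The calculation leading to \eqref{wt} now gives
\[
\bar w_t=\frac{mv}G\Big[\partial_i\big(GF_{ij}\partial_j\bar w\big)-F_{ij}G_{kl}u_{ik}u_{jl}\Big]+h\,(m\xi_k+vm_k)\,\partial_k\bar w.
\]
The vector $vDm$ is bounded, and it is tangent to the graph because $m$ has degree zero. For $\Psi=\Psi(\bar w)$, the two integrations by parts used for \eqref{evol} yield
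\begin{equation}\label{mevol}
\begin{split}
\frac d{dt}\int\Psi\phi\,d\mu=\int\Big\{&\Psi\big(\phi_t-mh\,\xi\cdot D\phi-mh^2\phi\big)-m\Psi'\langle\nabla\bar w,\nabla\phi\rangle_F\\
&-m(\Psi'+\Psi'')\phi|\nabla\bar w|_F^2-\Psi'\phi\,\mathcal R\Big\}\,d\mu,
\end{split}
\end{equation}
where
\[
\mathcal R=\frac{mv}GF_{ij}G_{kl}u_{ik}u_{jl}+m\Big\langle\nabla\bar w,\nabla\log\frac{mv^2}{G^2}\Big\rangle_F-h\,vDm\cdot\nabla\bar w.
\]
We use this formula twice.

First take $G=F$. Since $|h|+|\nabla m|\le C|A|$, we have $\mathcal R\ge c|A|^2-C|A||\nabla w|$. For $\Psi=e^{pw}$ the error $Cp|A||\nabla w|$ is absorbed by a fraction of $c(p|A|^2+p^2|\nabla w|^2)$, provided that $p\ge p_0$ with $p_0\ge2$ large. So \eqref{cacc} holds for $p\ge p_0$, and Lemma \ref{mvi} holds for every mobility.

Next take $G=F\sqrt m$, so that the middle term of $\mathcal R$ vanishes. We claim that there is a constant $k$ such that
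\begin{equation}\label{R}
\mathcal R\ge-Ch^2-\frac m2|\nabla\bar w|_F^2\qquad\text{wherever }\bar w\ge k.
\end{equation}
The last term of $\mathcal R$ is at least $-Ch^2-\frac m4|\nabla\bar w|_F^2$. If $G$ is convex, the first term is non-negative and \eqref{R} follows. In general the first term is at least $-C|A|^2$, which suffices for $n=1$, where $|A|\le C|h|$.

Suppose that $n=2$. The tangent vector $\tau=(G_1,G_2,G_iu_i)$ satisfies
\[
|A(\tau,\cdot)|=\frac GW|\nabla\bar w|,\qquad|\tau|\ge G_iu_i=G+G_3\ge cW\quad\text{for large }W.
\]
So $e=\tau/|\tau|$ has $|A(e,\cdot)|\le C|\nabla\bar w|/W$. In an orthonormal basis containing $e$, this controls all components of $A$ but one diagonal entry. That entry is controlled by $h$, which is the trace of $A$ against a uniformly positive form. Thus $|A|^2\le Ch^2+CW^{-2}|\nabla\bar w|^2$ for large $W$, and \eqref{R} follows for large $k$.

Let $\kappa$ be a smooth convex function with $\kappa=0$ on $(-\infty,k]$ and $\kappa'=1$ on $[k+1,\infty)$. For $0<\alpha\le1$ put $\Psi=\exp(\alpha\kappa(\bar w))$. Then
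\[
cv^\alpha\le\Psi\le Cv^\alpha,\qquad0\le\Psi'\le\alpha\Psi,\qquad\Psi''\ge0.
\]
As $\Psi'=0$ where $\bar w\le k$, \eqref{R} shows that for $\alpha\le\alpha_0(n,F,m)$,
\[
-\Psi'\mathcal R\le\frac m2\big(\Psi h^2+\Psi'|\nabla\bar w|_F^2\big).
\]
Half of each of these good terms therefore remains in \eqref{mevol}. We can now repeat the proof of Lemma \ref{key}, using \eqref{mevol} in place of \eqref{evol}. The terms containing $h$ contribute
\[
\Psi\Big(-q\psi^{q-1}h(ms-y)-\frac m2\psi^qh^2\Big)\le C\Psi q^2\psi^{q-2}(s^2+y^2).
\]
The terms containing $\nabla\bar w$ contribute at most $C\Psi'q^2\psi^{q-2}(|b^\top|^2+|Y-y\xi|^2)$, and $\Psi'\le\alpha\Psi$. So Lemma \ref{key} holds for $\alpha\le\alpha_0$, with $\frac q4(s-y)^2$ replaced by $C_0q(s^2+y^2)$ in the definition of $Z$.

This change only enlarges the constant $C_1$ in \eqref{Zvert}. Choosing $K$ so large that also $K^{-2}\le\alpha_0$, we finish as in the proof of Theorem \ref{general}.
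\end{proof}

\end{document}
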